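\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,theorem}

\newcommand{\X}{\mathfrak{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\db}{\bar\partial}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\res}{\mathsf{res}}
\newcommand{\pf}{\noindent\textit{Proof:} }
\newcommand{\pfl}{\noindent\textit{Proof of the lemma:} }
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
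\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Moduli of irregular flat connections and the non-abelian Hodge homeomorphism}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth complex quasi-projective variety. We consider flat bundles on $X$ with prescribed, possibly irregular, behavior at infinity, together with the corresponding Higgs bundles.

We prove two theorems. The first says that both kinds of objects have quasi-projective coarse moduli spaces, in the category of seminormal varieties. The second says that Mochizuki's wild non-abelian Hodge correspondence is a homeomorphism between these spaces. This extends Simpson's theorem from projective to quasi-projective varieties. The dimension, the ramification, the parabolic weights and the residues are arbitrary, and the singular points of the moduli spaces are included.
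\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In \cite{PT}, Pantev and To\"en study the derived stack of all algebraic flat bundles on a smooth variety $X$, with no regularity condition. When $X$ is not proper this stack is not algebraic, and they look for finite dimensional pieces of it by prescribing the behavior at infinity. For projective $X$, the model for such a theory is due to Simpson \cite{S3}: flat bundles and Higgs bundles have quasi-projective moduli spaces, and harmonic metrics define a homeomorphism between them. We prove these statements for every smooth quasi-projective complex variety and for arbitrary singularities at infinity.

Let $\X$ be a smooth projective compactification of $X$ whose boundary $D$ has simple normal crossings. A \emph{type} $\tau$ consists of a good set of irregular values at each point of $D$, and of parabolic weights and residue eigenvalues along each component of $D$. Let $M_{Dol}(\tau)$ be the set of isomorphism classes of polystable good filtered Higgs bundles of type $\tau$ with vanishing Chern numbers. Let $M_{DR}(\tau)$ be the analogous set of filtered flat bundles, for the type obtained from $\tau$ by the rule of Theorem~\ref{t-moch}. A good object $V$ which is an iterated extension of such polystable objects is called \emph{semiharmonic}, and we write $\gr V$ for their sum. Precise definitions are in Section~\ref{s-prelim}. Our first result constructs the moduli spaces.

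\begin{introthm}\label{ti1}
Let $M$ be $M_{Dol}(\tau)$ or $M_{DR}(\tau)$. There is a unique structure of seminormal quasi-projective variety on $M$ with the following properties.
\begin{enumerate}
\item[(a)] For every algebraic family $(V_s)_{s\in S}$ of semiharmonic objects of type $\tau$ over a seminormal variety $S$, the classifying map $s\mapsto \gr V_s$ is a morphism $S\to M$.
\item[(b)] A map from $M$ to a variety is a morphism as soon as its composites with all classifying maps are morphisms.
\end{enumerate}
\end{introthm}

\noindent
Mochizuki \cite{M2,M4} constructed a bijection between the two sets by means of harmonic metrics. Our main result is the following.

\begin{introthm}\label{ti2}
The wild non-abelian Hodge correspondence
$$M_{Dol}(\tau)\longrightarrow M_{DR}(\tau)$$
is a homeomorphism for the classical topologies. Moreover, the Hitchin map of $M_{Dol}(\tau)$ is proper.
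\end{introthm}

\noindent
Every flat bundle on $X$ has good formal structure on a suitable compactification \cite{Ke,M2}, so the theorems apply to all of them. Without reference to filtrations they give the next statement.

\begin{introcor}\label{ci3}
Let $V$ be an algebraic flat bundle on $X$ with good formal structure on $\X$. Consider the semisimple flat bundles which have good formal structure on $\X$, the same irregular values as $V$, and the same eigenvalues of formal monodromy along each component of $D$. They are the points of a quasi-projective variety $M_{DR}(\tau)$, which is homeomorphic to a moduli space of Higgs bundles.
\end{introcor}

\noindent
For regular singularities we also obtain a homeomorphism with the character variety (Corollary~\ref{c-betti}).

The difficulty is that the harmonic metrics of nearby objects need not be comparable. Their growth at infinity changes when the Jordan type of a residue jumps, and they can degenerate near a strictly polystable object. Their energy is usually infinite, and the monodromy does not control them. Our proof therefore never compares two harmonic metrics. It rests on three facts.
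\begin{itemize}
\item A bound on the characteristic polynomial of the Higgs field bounds the curvature in a Poincar\'e metric, uniformly up to the boundary (Section~\ref{s-uniform}).
\item Under such a bound, convergence of harmonic bundles on compact subsets of $X$ forces the associated algebraic objects on $\X$ to converge. In particular the weights cannot jump (Section~\ref{s-limits}).
\item Along a convergent sequence of irregular connections, the characteristic polynomials of the Higgs fields stay bounded (Section~\ref{s-energy}).
\end{itemize}
Both theorems are deduced from these facts in Section~\ref{s-main}.

\subsection*{Notations and conventions}
\addcontentsline{toc}{subsection}{Notations and conventions}

\begin{description}
\item[\emph{variety}] - a reduced separated scheme of finite type over $\CC$. Topological terms refer to the classical topology unless we say Zariski.
\item[$X$] - a smooth connected quasi-projective variety of dimension $d$.
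\item[$\X$] - a smooth projective compactification of $X$, with simple normal crossings boundary $D=\sum_{i\in I}D_i$.
\item[$L$] - a very ample line bundle on $\X$, used to define degrees. We put $F(m)=F\otimes L^m$.
\item[$r$, $e$] - the rank of our bundles, and the integer $r!$.
\item[\emph{root chart at $x$}] - the covering $z_j=t_j^e$ ($j\le\ell$), $z_j=t_j$ ($j>\ell$) of a coordinate polydisc centered at $x\in\X$ in which $D=\{z_1\cdots z_\ell=0\}$. We allow $\ell=0$.
\item[$\xi_1,\dots,\xi_d$] - the vector fields $t_j\partial_{t_j}$ ($j\le \ell$) and $\partial_{t_j}$ ($j>\ell$) on a root chart.
\item[$A$, $c$] - positive constants which may change from line to line. They never depend on the member of the sequence or family under discussion.
\end{description}

\section{A brief review of the known cases}

For $D=\emptyset$, Theorem~\ref{ti2} is Simpson's theorem \cite[II, Theorem~7.18]{S3}. Its proof uses a compactness theorem for harmonic bundles and the fact that harmonic metrics minimize energy.

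On a punctured curve with regular singularities, the bijection is due to Simpson \cite{S1}. It has been studied at the level of moduli spaces by many authors, see \cite{Ko,BGM,HKSZ}. For irregular singularities on curves, Sabbah \cite{Sa} constructed the harmonic metrics. Biquard and Boalch \cite{BB} established the correspondence for stable objects with diagonalizable irregular parts, and constructed hyperk\"ahler metrics on the smooth moduli spaces.

In higher dimension the bijection is known in general by the work of Mochizuki \cite{M1,M2,M4}. The closest results about its topology concern logarithmic connections with nilpotent residues and trivial weights. In that case Bakker, Brunebarbe and Tsimerman \cite{BBT} obtained a continuous bijection of moduli spaces, and Tran \cite{Tr} showed that it is a homeomorphism. We know of no earlier result of this kind for irregular singularities in dimension at least two.

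Esnault and Langer expected flat bundles of bounded rank and irregularity to have moduli of finite type, see \cite{HT}. Mochizuki \cite{M5} recently proved that all these bundles occur in one algebraic family. Theorem~\ref{ti1} provides a separated moduli space for each type.

Several ideas below are borrowed. The curvature estimate is a uniform version of Simpson's main estimate \cite{S1} and of Mochizuki's asymptotic orthogonality \cite{M2,M3}. Convergence of the parabolic bundles attached to tame harmonic bundles appears in \cite{M1}. We follow sections through a limit by $L^2$ estimates, as Donaldson and Sun do in \cite{DS}. Reduction to a curve is standard in the subject \cite{S2,M1,Tr}, and boundedness is reduced to Maruyama's theorem as in \cite{M5}.

\section{Preliminaries}\label{s-prelim}

This section recalls the objects and Mochizuki's theorem. We then build a parameter space and choose a curve which separates its members.

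\subsection{Filtered $\lambda$-flat bundles}

We follow \cite[Section~2]{M4}. A \emph{filtered bundle} $V$ is a vector bundle on $X$ with extensions $\cP_aV$ to vector bundles on $\X$, indexed by $a\in\RR^I$, which are locally of the form
\begin{equation}\label{e-split}
\cP_aV=\bigoplus_{j=1}^r\OO\cdot v_j\prod_i z_i^{-\lfloor a_i-w_{ij}\rfloor}.
\end{equation}
Here $z_i$ is a local equation of $D_i$. The classes of $w_{i1},\dots,w_{ir}$ in $\RR/\ZZ$ are the \emph{weights} along $D_i$. Filtered bundles have duals, tensor products, pull-backs and Chern classes.

A \emph{filtered $\lambda$-flat bundle}, for $\lambda\in\CC$, carries in addition an operator $\DD:V\to V\otimes\Omega^1$, meromorphic along $D$, with $\DD(fs)=\lambda s\,df+f\DD s$ and $\DD^2=0$. For $\lambda=0$ this is a Higgs bundle and for $\lambda=1$ a flat bundle. Slope stability is tested on $\DD$-invariant subsheaves with the induced filtration. A \emph{family} over $S$ is given by the same data on $S\times\X$, with a relative $\DD$ and constant weights. By Nakayama's lemma, condition \eqref{e-split} is open in flat families of sheaves $\cP_a$.

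We call $V$ \emph{good} if, on a root chart at each $x\in D$, its formal completion has a decomposition compatible with $\cP$ and $\DD$ of the form
\begin{equation}\label{e-good}
\widehat V=\bigoplus_{\fa\in\Theta_x}\widehat V_\fa,\qquad
(\DD-d\fa)\,\cP_a\widehat V_\fa\subset \cP_a\widehat V_\fa\otimes\Omega^1(\log D).
\end{equation}
Here $\Theta_x$ is a good set of irregular values in the sense of \cite{M4}. Its elements are germs of meromorphic functions with poles along $D$, modulo holomorphic ones. We count $\fa$ with multiplicity $r_\fa=\operatorname{rank}\widehat V_\fa$. The only property of good sets that our estimates use is that
\begin{equation}\label{e-diff}
\fa-\fb=t^{-\bm}g\qquad(\fa\ne\fb),
\end{equation}
with $0\neq\bm\in\mathbb N^\ell$ and $g$ a unit. The ramification order $e=r!$ always suffices, since the Galois group permutes at most $r$ values.

The operator $\DD-\bigoplus d\fa$ has a residue on the graded piece of $V$ of weight $a$ along $D_i$, and its eigenvalues $\alpha$ are constant. The $r$ pairs $(a,\alpha)$, taken modulo $(1,-\lambda)$, form the \emph{KMS spectrum} $K_i$. The \emph{type} of $V$ is the collection of the multisets $\Theta_x$ and $K_i$.

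\begin{df}
A filtered $\lambda$-flat bundle is \emph{of harmonic type} if it is good and polystable, and if $c_1\cdot L^{d-1}=\ch_2\cdot L^{d-2}=0$. A good $V$ is \emph{semiharmonic} if it has a filtration by $\DD$-invariant subbundles whose associated graded object $\gr V$ is a filtered $\lambda$-flat bundle of harmonic type, of the same type as $V$.
\end{df}

\subsection{Harmonic bundles}

Choose a metric $h_L$ on $L$ with positive curvature form $\omega_L$. Let $\sigma_i$ be the canonical section of $\OO(D_i)$, and choose metrics with $|\sigma_i|\le1/2$. Put
$$\psi=\sum_i\log(-\log|\sigma_i|^2),\qquad \omega=\omega_L-\epsilon_0\, i\partial\db\psi .$$
For a small fixed $\epsilon_0>0$, the form $\omega\ge\omega_L/2$ is a complete K\"ahler metric on $X$ of Poincar\'e type, and $|d\psi|_\omega$ is bounded. It is the curvature of the metric $h_L\exp(\epsilon_0\psi)$.

A harmonic bundle $H=(E,\db,\theta,h)$ on $X$ gives holomorphic bundles $\mathcal E^\lambda=(E,\db+\lambda\theta^\dagger)$, with flat $\lambda$-connections $\lambda\partial_h+\theta$. The Chern curvature of $\mathcal E^\lambda$ is $-(1+|\lambda|^2)[\theta,\theta^\dagger]$. We call $H$ \emph{good wild} if, on a root chart at each $x\in D$, there is a decomposition $(E,\theta)=\bigoplus_{\fa\in\Theta_x}(E_\fa,\theta_\fa)$ with $\Theta_x$ good, such that the polynomials
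$$P_{\fa,j}(T)=\det\big(T-(\theta_\fa-d\fa)(\xi_j)\big)$$
extend holomorphically across $D$. Let $\cP_a$ be the sheaf of holomorphic sections of $\mathcal E^\lambda$ with $|s|_h=O(\prod|z_i|^{-a_i-\epsilon})$ for all $\epsilon>0$. We denote the resulting object by $V^\lambda(H)$.

\begin{thm}[Mochizuki]\label{t-moch}
\begin{enumerate}
\item[(1)] If $H$ is good wild, then $[\theta,\theta^\dagger]$ is bounded with respect to $h$ and $\omega$.
\item[(2)] For each $\lambda$, the map $H\mapsto V^\lambda(H)$ is a bijection from isomorphism classes of good wild harmonic bundles to isomorphism classes of filtered $\lambda$-flat bundles of harmonic type. It commutes with restriction to curves transversal to $D$ and with ramified coverings of curves. Moreover $c_1(V^\lambda(H))=0$ in $H^2(\X,\RR)$.
\item[(3)] The irregular values of $V^\lambda(H)$ are the $(1+|\lambda|^2)\fa$, with multiplicities $\operatorname{rank}E_\fa$. Its KMS spectra are the images of those of $V^0(H)$ under
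$$(a,\alpha)\longmapsto\big(a+2\re(\lambda\bar\alpha),\ \alpha-\lambda a-\lambda^2\bar\alpha\big).$$
\end{enumerate}
\end{thm}

\noindent
See \cite[Sections~7.2, 7.4, 8.2, 21.3]{M2} and \cite[Theorem~1.1 and Section~2]{M4}.

From now on we fix a type $\tau=(\Theta,K)$, and we write $\tau^\lambda$ for its transform under (3). Let $\cH(\tau)$ be the set of isomorphism classes of good wild $H$ such that $V^0(H)$ has type $\tau$. We may assume that it is non-empty. The functors $V^0$ and $V^1$ identify $\cH(\tau)$ with $M_{Dol}(\tau)$ and with $M_{DR}(\tau)$.

Fix $N\geq1$ such that all good objects of type $\tau^\lambda$ satisfy $\DD\cP_a\subset\cP_a\otimes\Omega^1(ND)$. The characteristic polynomial of $\theta$ is then a point
$$\chi(H)\in B=\bigoplus_{j=1}^rH^0\big(\X,\operatorname{Sym}^j(\Omega^1(ND))\big),$$
and $\chi$ is the Hitchin map.

\subsection{A parameter space}

\begin{prop}\label{p-bounded}
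For fixed $\lambda$ and $a$, the bundles $\cP_aV^\lambda(H)$ with $H\in\cH(\tau)$ form a bounded family.
\end{prop}

\pf Put $F_a=\cP_aV^\lambda(H)$. We may restrict to $a\in[0,1]^I$. Since the filtered $c_1$ vanishes, the real class $c_1(F_a)$ depends only on $\tau$ and $a$.

Embed $\Omega^1(ND)$ in a sum of copies of some $\OO(m_1)$. A step of the Harder--Narasimhan filtration of $F_a$ at which the slope drops by more than $m_1L^d$ is $\DD$-invariant. Its filtered degree is then at most $0$, so its slope is bounded above. It follows that $\mu_{\max}(F_a)\le A$. This concludes the proof if $d=1$.

If $d\ge2$, Bogomolov's inequality and the Hodge index theorem, applied to the same filtration, give $\ch_2(F_a)L^{d-2}\le A$ \cite[Theorem~5.1]{La}. By the formula for the filtered Chern character \cite{IS}, the mean of $\ch_2(F_a)L^{d-2}$ over $[0,1]^I$ differs from the filtered number $\ch_2\cdot L^{d-2}=0$ by a bounded amount. The function $a\mapsto F_a$ is constant on each of finitely many boxes determined by the weights. Hence each $\ch_2(F_a)L^{d-2}$ is also bounded below. Maruyama's theorem \cite[Theorem~4.4]{La} now gives boundedness. \qed

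Let $\lambda\in\{0,1\}$ and let $m$ be large. We let $R_\lambda$ be the variety parametrizing the following data.
\begin{itemize}
\item A filtered bundle $V$ with the weights of $\tau^\lambda$. For $a\in[-1,0]^I$ we require $\cP_aV$ to be $m$-regular, with one of the Hilbert polynomials that occur in Proposition~\ref{p-bounded}. We also require $\cP_0V\otimes\Omega^1(ND)(2m)$ to have no higher cohomology.
\item A basis $(s_j)$ of $H^0(\cP_0V(m))$.
\item A flat $\lambda$-connection with $\DD\cP_a\subset\cP_a\otimes\Omega^1(ND)$.
\end{itemize}
The first two items form a locally closed subvariety of a product of Quot schemes. For a fixed non-zero $u\in H^0(L^m)$, the third is recorded by the sections $u^2\DD(s_j/u)$ of $\cP_0V\otimes\Omega^1(ND)(2m)$. This realizes $R_\lambda$ as a closed subvariety of a vector bundle over the variety of the first two items. There is a tautological family over $R_\lambda$, in which every $V^\lambda(H)$ with $H\in\cH(\tau)$ occurs.

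\begin{lem}\label{l-crit}
Let $V_n$, $n\le\infty$, occur in $R_\lambda$. Suppose that their restrictions to a ball $U\subset X$ are identified as smooth bundles so that, in the $C^\infty$ topology,
\begin{enumerate}
\item[(1)] the holomorphic structures and the $\lambda$-connections converge;
\item[(2)] for all $a\in[-1,0]^I$ and $k\ge m$, suitable bases of $H^0(\X,\cP_aV_n(k))$ converge to a basis of $H^0(\X,\cP_aV_\infty(k))$.
\end{enumerate}
Then $V_n$ is the fiber at a point $y_n\in R_\lambda$, with $y_n\to y_\infty$.
\end{lem}

\pf Define $y_n$ by the given basis of $H^0(\cP_0V_n(m))$. Sections are determined by their restrictions to $U$. Hence the matrices of the maps
$$H^0(\cP_0V_n(m))\otimes H^0(L^{k-m})\longrightarrow H^0(\cP_0V_n(k))\longleftarrow H^0(\cP_aV_n(k))$$
converge. For large $k$ these maps give Grothendieck's embedding of the Quot schemes in Grassmannians, so the first two items converge. The sections $u^2\DD(s_j/u)$ lie in a vector bundle whose fibers inject into the sections over $U$. They converge on $U$, and therefore in that bundle. \qed

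\subsection{Restriction to a curve}

\begin{prop}\label{p-curve}
There is a smooth connected curve $C\subset\X$, transversal to $D$, with the following properties.
\begin{enumerate}
\item[(1)] For $\lambda=0,1$, two members of $R_\lambda$ are isomorphic if their restrictions to $C$ are isomorphic.
\item[(2)] Restriction of symmetric differentials to $C$ is injective on $B$.
\end{enumerate}
\end{prop}

\pf If $d=1$ take $C=\X$. Otherwise, since $B$ is finite dimensional, evaluation on finitely many tangent vectors at distinct points of $X$ is injective on $B$. For $k\gg0$, Bertini's theorem gives a smooth complete intersection $C$ of $d-1$ divisors in $|L^k|$ which is transversal to $D$ and tangent to these vectors. This proves (2).

For $V,V'$ in $R_\lambda$ put $F=\cP_0\mathcal Hom(V,V')$ and $G=F(ND)$. These vector bundles form bounded families. By Serre duality and Serre vanishing, we can take $k$ so large that $F$, $G$ and $G\otimes\Omega^1$ have no cohomology in degrees less than $d$ after any twist by $L^{-k'}$ with $k'\ge k$. The Koszul complex shows that restriction to $C$ is bijective on their global sections, and that $H^0(C,G(-k))=0$. The conormal bundle of $C$ is $\OO_C(-k)^{d-1}$, so $H^0(\X,G\otimes\Omega^1)$ injects into $H^0(C,G\otimes\Omega^1_C)$. Thus a morphism $V|_C\to V'|_C$ extends uniquely to a section $\phi$ of $F$, and $\DD\phi=0$. Applying this to an isomorphism and to its inverse gives (1). \qed

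On $C$, consider the semistable filtered $\lambda$-flat bundles of degree $0$ with the weights of $\tau^\lambda$ and with $\DD\cP_a\subset\cP_a\otimes\Omega^1_C(ND)$. They are parabolic modules over the ring of operators generated by $T_C(-ND)$. They have a quasi-projective coarse moduli scheme $M^C_\lambda$, whose points are the polystable objects. It is a geometric invariant theory quotient of a scheme carrying a family (\cite[Theorem~1.1]{Al}, and \cite{Yo} for $\lambda=0$).

Two consequences will be used. Polystability on $C$ is a constructible condition in families. Moreover, the Kempf--Ness set of an affine quotient consists of points with closed orbit and maps properly onto the quotient \cite{Ne}. This gives the following lifting property.
\begin{equation}\label{e-KN}
\parbox{0.85\textwidth}{A convergent sequence in $M^C_\lambda$ has a subsequence whose polystable representatives are the fibers of one family at a convergent sequence of points.}
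\end{equation}

By Theorem~\ref{t-moch}, $V^\lambda(H)|_C$ is polystable of degree $0$. By Proposition~\ref{p-curve} we get injective maps
$$\res_\lambda:\cH(\tau)\longrightarrow M^C_\lambda\qquad(\lambda=0,1).$$
If $V$ is semiharmonic of type $\tau^\lambda$, then $V|_C$ is semistable and defines the same point as $(\gr V)|_C$. In particular $\gr V$ does not depend on the chosen filtration.

\section{Uniform estimates at infinity}\label{s-uniform}

Throughout this section $B_0\subset B$ is a bounded set, and we consider the $H\in\cH(\tau)$ with $\chi(H)\in B_0$. We first locate the eigenvalues of $\theta$ and then bound the curvature.

\subsection{The eigenvalues of the Higgs field}

The decomposition of a good wild $H$ exists on a neighborhood which depends on $H$. The next lemma makes that neighborhood uniform. For $x\in X$ we put $\Theta_x=\{0\}$.

\begin{lem}\label{l-spec}
Every $x\in\X$ has a root chart $U$, independent of $H$, with the following properties.
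\begin{enumerate}
\item[(1)] At each point of $U-D$, exactly $r_\fa$ joint eigenvalues of $\theta$ lie within distance $A$ of $d\fa$, in the frame $(\xi_j)$. The corresponding closed balls are disjoint, so the decomposition $E=\bigoplus E_\fa$ extends over $U-D$.
\item[(2)] The polynomials $P_{\fa,j}$ are holomorphic on $U$, with coefficients bounded by $A$.
\item[(3)] For $j\le \ell$, the restriction of $P_{\fa,j}$ to $t_j=0$ is constant. Its roots are of the form $e\alpha$, with $(a,\alpha)\in K_j$.
\end{enumerate}
\end{lem}

\pf Fix representatives of the $\fa\in\Theta_x$. Let $\Gamma$ be a small closed ball centered at $\xi_1+\dots+\xi_\ell$ in the space of constant linear combinations of the $\xi_j$. If $\Gamma$ and $U$ are small enough, \eqref{e-diff} shows that $\xi(\fa-\fb)$ is $t^{-\bm}$ times a unit on $U$ for all $\xi\in\Gamma$. Put
$$Q_{\fa,\xi}(T)=\det\big(T+\xi\fa-\theta(\xi)\big)\prod_{\fb\ne\fa}\big(\xi(\fa-\fb)\big)^{-r_\fb}.$$
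Its coefficients are meromorphic on $U$, with poles along $D$, and they depend only on $\xi$ and $\chi(H)$.

Near the origin, $Q_{\fa,\xi}$ is the product of $\det(T-(\theta_\fa-d\fa)(\xi))$ and of holomorphic polynomials which equal $1$ at the origin. So its coefficients are holomorphic on all of $U$, and at the origin it is monic of degree $r_\fa$. The coefficients are uniformly bounded on a torus disjoint from $D$. By the maximum principle they are uniformly bounded on a smaller chart. Rouch\'e's theorem now gives $A$ and a still smaller chart, both independent of $H$ and $\xi$, on which $Q_{\fa,\xi}$ has exactly $r_\fa$ roots in $|T|<A$.

Shrink $U$ once more, so that the $|\xi(\fa-\fb)|$ are large compared with $A$. Each joint eigenvalue $\mu$ then satisfies $|\mu(\xi)-\xi\fa|<A$ for exactly one $\fa$. This $\fa$ does not depend on $\xi$, because $\Gamma$ is connected. As $\Gamma$ has interior points, $\mu-d\fa$ is bounded in the frame $(\xi_j)$. This gives (1), and (2) follows from Riemann's extension theorem. Statement (3) holds near the origin by the definition of $K_j$, and hence on all of $t_j=0$. \qed

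\subsection{The curvature}

We use two elementary facts. Let $f$ be a matrix and $\Pi$ the orthogonal projection on an $f$-invariant subspace. Then $\tr(\Pi[f,f^\dagger])=|\Pi f(1-\Pi)|^2$. Consequently, in any unitary basis in which $f$ is upper triangular,
\begin{equation}\label{e-henrici}
|\text{strictly upper triangular part of } f|^2\le A\,|[f,f^\dagger]| .
\end{equation}
Next, write $\theta=\sum f_j\,dw_j$ in local coordinates and put $\Delta=\sum\partial_j\db_j$. Let $s$ be a holomorphic endomorphism which commutes with the $f_j$. The formula for the curvature gives Simpson's inequality
\begin{equation}\label{e-bochner}
\Delta|s|^2\ge\sum_j|[f_j^\dagger,s]|^2 .
\end{equation}

\begin{prop}\label{p-curv}
There is a constant $A$ such that $|[\theta,\theta^\dagger]|_{h,\omega}\le A$ on $X$ for all $H\in\cH(\tau)$ with $\chi(H)\in B_0$.
\end{prop}

\pf Suppose that $\kappa_n^2=\sup_X|[\theta_n,\theta_n^\dagger]|$ tends to infinity along a sequence $H_n$. Each $\kappa_n$ is finite by Theorem~\ref{t-moch}. Choose points $p_n$ at which half of the supremum is attained. We may assume that $p_n\to x\in\X$, and we lift the $p_n$ to the root chart of Lemma~\ref{l-spec}. We often omit the index $n$.

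\smallskip\noindent\emph{Step 1: rescaling.} Put $y_j=-\log|t_j(p_n)|$ for $j\le\ell$. On a fixed small ball $|\zeta|<c$, use the parametrization
$$t_j=t_j(p_n)\exp(y_j\zeta_j)\quad(j\le\ell),\qquad t_j=t_j(p_n)+\zeta_j\quad(j>\ell).$$
The pull-backs of $\omega$ are uniformly equivalent to the Euclidean metric. Consider the finitely many forms
$$\eta=d\fa+\sum_{j\le\ell}e\alpha_j\,dt_j/t_j,\qquad \fa\in\Theta_x,\quad (a_j,\alpha_j)\in K_j .$$
By Lemma~\ref{l-spec}, the roots of $P_{\fa,j}$ for $j\le\ell$ are within $A|t_j|^{1/r}$ of the numbers $e\alpha_j$. Hence every joint eigenvalue of $\theta$ is at bounded $\omega$-distance from one of the $\eta$.

Let $\gamma$ be a difference of two of these forms, viewed as a $\CC^d$-valued function of $\zeta$. We claim that
$$|\partial\gamma|\le A|\gamma|\log(2+|\gamma|).$$
If the two forms have the same $\fa$, then $\gamma$ is constant. Otherwise $\gamma$ is $d(t^{-\bm}g)$ plus a constant. Let $Y$ be the largest $y_j$ with $m_j\ne0$. For $j\le\ell$ we have $\partial/\partial\zeta_j=y_j\xi_j$, and $y_j^2|t_j|$ is bounded. So $|\partial\gamma|\le AY^2|t^{-\bm}|$. The component of $\gamma$ whose index realizes $Y$ gives $|\gamma|\ge cY|t^{-\bm}|\ge c\exp(Y/2)$. The claim follows.

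Now use the coordinates $w=\kappa_n\zeta$ on the ball $|w|\le3\varrho_n$, where $\varrho_n=\kappa_n^{1/2}$. Write $\theta=\sum f_j\,dw_j$, and express the $\eta$ and $\gamma$ in the same frame. We have
\begin{equation}\label{e-resc}
|[f_i,f_j^\dagger]|\le A,\qquad \max_{i,j}|[f_i,f_j^\dagger]|(0)\ge c,\qquad |\partial\gamma|\le\epsilon_n|\gamma|\log(2+|\gamma|),
\end{equation}
with $\epsilon_n=A\kappa_n^{-1}\log\kappa_n$. In particular $\epsilon_n\varrho_n\to0$.

Pass to a subsequence along which each $|\gamma(0)|$ either tends to $0$ or stays away from $0$. By \eqref{e-resc} the same alternative holds uniformly on the ball. Grouping the $\eta$ accordingly, we get holomorphic functions $\eta_1,\dots,\eta_q$ at mutual distance at least some $\delta>0$. Every joint eigenvalue is within $o(1)$ of one of them. Let $\pi_1,\dots,\pi_q$ be the corresponding holomorphic spectral projectors, and put $\nu_j=f_j-\sum_u\eta_{u,j}\pi_u$. The eigenvalues of $\nu_j$ tend to $0$ uniformly.

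\smallskip\noindent\emph{Step 2: the projectors become orthogonal.} For a non-empty proper subset $S\subset\{1,\dots,q\}$ put
$$\pi_S=\sum_{u\in S}\pi_u,\qquad g_S=\min_{u\in S,\,v\notin S}|\eta_u-\eta_v|\ge\delta .$$
We show that $\pi_S$ is bounded and that
\begin{equation}\label{e-orth}
g_S^2\,|\pi_S-\pi_S^\dagger|\longrightarrow0\qquad\text{uniformly on }|w|\le\varrho_n .
\end{equation}
With respect to the image of $\pi_S$ and its orthogonal complement, write
$$\pi_S=\begin{pmatrix}1&X_S\\0&0\end{pmatrix},\qquad f_j=\begin{pmatrix}f_j'&b_j\\0&f_j''\end{pmatrix}.$$
These matrices commute, so $b_j=T_jX_S$, where $T_jZ=f_j'Z-Zf_j''$. By \eqref{e-henrici} and \eqref{e-resc}, the $T_j$ are simultaneously triangular in a unitary basis, with bounded off-diagonal parts. Their joint eigenvalues have length at least $g_S/2$. For a suitable unit vector $v$, all eigenvalues of $\sum v_jT_j$ therefore have modulus at least $cg_S$. Since $g_S\ge\delta$, the inverse of this operator has norm at most $A/g_S$. Hence
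$$\sum_j|b_j|^2\ge c\,g_S^2|X_S|^2 .$$
The $b_j$ are bounded by \eqref{e-henrici}, so $X_S$ is bounded.

The lower left block of $[f_j^\dagger,\pi_S]$ is $b_j^\dagger$, and $|\pi_S|^2-|X_S|^2$ is constant. So \eqref{e-bochner} gives $\Delta|X_S|^2\ge c\,g_S^2|X_S|^2$. Take a point with $|w|\le\varrho_n$, and let $g$ be the value of $g_S$ there. By \eqref{e-resc} we have $g_S\ge g/2$ on the ball of radius $\varrho_n/\log(2+g)$ around it. Comparison with a sum of hyperbolic cosines of the real coordinates gives, at the center,
$$|X_S|^2\le A\exp\big(-c\,g\varrho_n/\log(2+g)\big).$$
This implies \eqref{e-orth}.

\smallskip\noindent\emph{Step 3: conclusion.} The $\nu_j$ are bounded. Indeed the $\pi_u$ are bounded, and $f_j-\eta_{u,j}$ is bounded on the image of $\pi_u$ by \eqref{e-henrici}.

At a given point, choose a spanning tree of minimal length on $\eta_1,\dots,\eta_q\in\CC^d$, rooted at $\eta_1$. Removing an edge cuts off a subset $S$ not containing the root. The edge, oriented away from the root, is a vector $\gamma_S$, and minimality gives $|\gamma_S|=g_S$. Summing over the edges,
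$$f_j=\eta_{1,j}+\sum_S\gamma_{S,j}\,\pi_S+\nu_j .$$
If $s$ commutes with $\pi_S$, then $|[\pi_S,s^\dagger]|\le2|s|\,|\pi_S-\pi_S^\dagger|$. We apply this with $s=\nu_j$, and with $s=\pi_{S'}$ when $g_{S'}\le g_S$. By \eqref{e-orth} we get, uniformly on $|w|\le\varrho_n$,
$$[f_i,f_j^\dagger]=[\nu_i,\nu_j^\dagger]+o(1),\qquad [f_j^\dagger,\nu_j]=[\nu_j^\dagger,\nu_j]+o(1).$$
Put $W=\sum|\nu_j|^2$. The eigenvalues of the $\nu_j$ tend to $0$, so \eqref{e-bochner} and \eqref{e-henrici} give $\Delta W\ge cW^2-o(1)$. Since $W$ is bounded, for a large fixed $A$ the function $W-A|w|^2/\varrho_n^2$ has an interior maximum on $|w|\le\varrho_n$. At that point $\Delta W\le Ad/\varrho_n^2$, so $W=o(1)$ there. Hence $W(0)\to0$. Thus $[f_i,f_j^\dagger](0)\to0$, which contradicts \eqref{e-resc}. \qed

\section{Limits of harmonic bundles}\label{s-limits}

We now turn the curvature bound into a compactness theorem for the algebraic objects.

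\begin{thm}\label{t-compact}
Let $H_n\in\cH(\tau)$ be a sequence with $\chi(H_n)$ bounded. After passing to a subsequence, there is an $H_\infty\in\cH(\tau)$ with the following properties.
\begin{enumerate}
\item[(1)] $H_n\to H_\infty$ in the $C^\infty$ topology on compact subsets of $X$, for suitable identifications of the underlying smooth bundles.
\item[(2)] For $\lambda=0,1$, there are points $y_n\to y_\infty$ in $R_\lambda$ whose fibers are $V^\lambda(H_n)$ and $V^\lambda(H_\infty)$.
\end{enumerate}
\end{thm}

\pf By Proposition~\ref{p-curv} and \eqref{e-henrici}, the $\theta_n$ are bounded on compact subsets of $X$. In local flat frames which are unitary at a point, the $h_n$ are thus harmonic maps with bounded differential. So all their derivatives are locally bounded. As in \cite[II, Section~7]{S3}, a subsequence converges in the sense of (1) to a harmonic bundle $H_\infty$ on $X$. The conclusions of Lemma~\ref{l-spec} pass to the limit, so $H_\infty$ is good wild with irregular values $\Theta$. It remains to determine its KMS spectra and to prove (2).

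Fix any $\lambda\in\CC$ and put $V_n=V^\lambda(H_n)$ for $n\le\infty$. Call $a\in\RR^I$ \emph{generic} if no $a_i$ is a weight of $\tau^\lambda$ or of $V_\infty$ along $D_i$. For generic $a$ and $k\ge0$ put $W_n=H^0(\X,\cP_aV_n(k))$ and
$$\|s\|^2=\int_X|s|^2\exp(k\epsilon_0\psi)\prod_i|\sigma_i|^{2a_i-2}\,dV .$$
Here $|s|$ is computed with $h_n$ and $h_L$, and $dV$ is a smooth volume form on $\X$.

\begin{lem}\label{l-sections}
After passing to a subsequence, orthonormal bases of the $W_n$ converge in $C^\infty$ on compact sets to an orthonormal family in $W_\infty$. If $k$ is large enough, this family is a basis.
\end{lem}

\pfl By Proposition~\ref{p-curv} there is a constant $A_0$ such that every holomorphic section $s$ on $X$ satisfies
$$i\partial\db\log|s|^2\ge-A_0\omega-k\omega_L .$$
In other words, $\log|s|^2-A_0\epsilon_0\psi$ is $(A_0+k)\omega_L$-plurisubharmonic on $X$. Apply the mean value inequality on polydiscs whose radii are half the distances to the $D_i$. It shows that a section of finite norm satisfies $|s|^2\le A\|s\|^2\exp(A\psi)\prod|\sigma_i|^{-2a_i}$, and so lies in $W_n$.

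Conversely, choose $\delta>0$ such that $\cP_aV_n=\cP_{a-2\delta}V_n$ for all $n\le\infty$. This is possible because all the $V_n$ with $n<\infty$ have the same weights. For $s\in W_n$ the function
$$u=\log|s|^2-A_0\epsilon_0\psi+\sum_i(a_i-\delta)\log|\sigma_i|^2$$
is bounded above. So $s$ has finite norm, and $u$ extends to an $A\omega_L$-plurisubharmonic function on $\X$. Such functions, normalized by $\sup u=0$, form a compact subset of $L^1$ \cite{GZ}. For a fixed ball $U\Subset X$ we therefore have $\sup_\X u\le\sup_Uu+A$. Also $\sup_U|s|^2\le A\|s\|^2$. Consequently the integrand defining $\|s\|^2$ is at most
$$A\|s\|^2\exp(A\psi)\prod_i|\sigma_i|^{2\delta-2}.$$
This is a multiple of a fixed integrable function. Elliptic regularity and dominated convergence now show that orthonormal families in $W_n$ subconverge to orthonormal families in $W_\infty$. In particular $\dim W_n$ is bounded, and the first assertion follows.

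For the second, regard sections as $(d,0)$-forms with values in $\mathcal E_n^\lambda\otimes L^k\otimes K_\X^{-1}$. The metric on this bundle which defines our norm has curvature at least $(k-A)\omega$ in the sense of Nakano, with $A$ independent of $n$ and $k$. For $k\ge A+1$, the theorem of H\"ormander and Demailly \cite[VIII.6.1]{Dem} on the complete manifold $(X,\omega)$ solves $\db_nv=f$ with $\|v\|\le\|f\|$, for every closed $f$ of finite norm.

Let $s\in W_\infty$. Put $\beta_j=\beta(\psi/j)$, where $\beta$ is a compactly supported function equal to $1$ near $0$. For large $n$ we can view $\beta_js$ as a section of $\mathcal E^\lambda_n\otimes L^k$. Since $|d\psi|_\omega$ is bounded,
$$\limsup_n\|\db_n(\beta_js)\|\le A\|s\|/j .$$
So there are $s_n\in W_n$ with $\limsup_n\|s_n-\beta_js\|\le A\|s\|/j$. A limit of the $s_n$ lies in the span of our orthonormal family, at distance at most $A\|s\|/j$ from $\beta_js$. Letting $j\to\infty$ shows that $s$ lies in this span. \qed

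We return to the theorem. By Proposition~\ref{p-bounded} we may assume that the Hilbert polynomial of $\cP_aV_n$ is independent of $n<\infty$. It computes $\dim W_n$ for all $k$ beyond a uniform bound. By the lemma and a diagonal argument, it is also the Hilbert polynomial of $\cP_aV_\infty$. In particular, for all generic $a$, the degree of $\cP_aV_\infty$ is the one prescribed by $\tau^\lambda$. When $a_i$ crosses a weight, this degree jumps by the multiplicity of the weight times $\deg D_i$. Hence $V^\lambda(H_\infty)$ has the weights of $\tau^\lambda$, with the same multiplicities.

This holds for every $\lambda$. Let $K_i'$ be the KMS spectrum of $V^0(H_\infty)$. For a general $\lambda$, the map
$$(a,\alpha)\longmapsto a+2\re(\lambda\bar\alpha)\in\RR/\ZZ$$
is injective on the finite subset of $\RR/\ZZ\times\CC$ underlying $K_i\cup K_i'$. By Theorem~\ref{t-moch}(3) we conclude that $K_i'=K_i$. So $H_\infty\in\cH(\tau)$.

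Finally let $\lambda\in\{0,1\}$. All the $V_n$ with $n\le\infty$ occur in $R_\lambda$, and every lattice is of the form $\cP_a$ with $a$ generic. Equality of Hilbert polynomials and $m$-regularity give $\dim W_n=\dim W_\infty$ for all the lattices and twists that appear in Lemma~\ref{l-crit}. The first assertion of Lemma~\ref{l-sections} therefore gives convergence of bases. Lemma~\ref{l-crit} yields (2). \qed

\section{The energy bound}\label{s-energy}

To apply Theorem~\ref{t-compact} on the de Rham side we must control the Higgs field in terms of the connection. It is enough to do this on a curve. The following proposition takes the place of the energy minimization used in the projective case.

\begin{prop}\label{p-energy}
Let $H_n$ be good wild harmonic bundles of one type on a punctured compact Riemann surface $C$. Suppose that the $V^1(H_n)$ are the fibers of an analytic family of filtered flat bundles at a convergent sequence of points. Then the characteristic polynomials of the Higgs fields are bounded.
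\end{prop}

\pf We may pass to subsequences. After pulling back to a ramified covering, we may also assume that the irregular values are unramified. Put $F_n=\cP_0V^1(H_n)$, with connection $\nabla_n$. The family provides local frames of the $F_n$ in which the connection matrices converge.

\smallskip\noindent\emph{Step 1: a uniform normal form.} Let $z$ be a coordinate at a puncture. Let $\mathfrak A$ be the diagonal matrix of irregular values, with equal values grouped in blocks, and let $k$ be a large integer. We claim that, after a convergent sequence of gauge transformations on a fixed disc,
\begin{equation}\label{e-normal}
\nabla_n=d+d\mathfrak A+B_n(z)\,dz/z,
\end{equation}
where the $B_n$ are holomorphic and convergent, are block diagonal modulo $z^k$, and are upper triangular at $z=0$.

We first block diagonalize formally, with convergence of each Taylor coefficient. If there is only one irregular value, there is nothing to do. Otherwise subtract one of the $d\fa$ from $\nabla_n$. By \eqref{e-good}, the leading coefficient of the connection matrix is now semisimple and not scalar, with eigenvalues and multiplicities independent of $n$. Its eigenprojectors are fixed polynomials in it, so it is diagonalized by a convergent sequence of constant matrices.

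The classical splitting lemma \cite[Section~11]{Wa} then separates the eigenspaces. It does so by a formal gauge transformation whose coefficients are polynomials in those of the connection matrix. Each of the resulting blocks is a sum of some of the summands in \eqref{e-good}, so we can proceed by induction on the rank. Truncating the formal gauge transformations at a high order gives \eqref{e-normal}. Constant unitary matrices in each block make $B_n(0)$ upper triangular.

\smallskip\noindent\emph{Step 2: model metrics.} Let $v_1,\dots,v_r$ be the frame of \eqref{e-normal}. Near the puncture, define a metric $h^\circ_n$ by making this frame orthogonal, with $|v_j|=|z|^{-j/r}$. Away from the punctures, glue it to a fixed smooth metric on the family.

In the normalized frame the connection form is $\Lambda+\Xi$. Here $\Lambda$ is the sum of $d\mathfrak A$ and of constant diagonal multiples of $dz/z$ and $d\log|z|$. The entries of $\Xi$ are
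$$\Xi_{ij}=|z|^{(j-i)/r}\big(B_{n,ij}(z)-\delta_{ij}B_{n,ii}(0)\big)\,dz/z .$$
In the cylindrical coordinate $\log z$, the form $\Xi$ and its derivatives are $O(|z|^{1/r})$. Its entries between different blocks are $O(|z|^{k-1})$.

For a connection form $\sum\Omega_\mu dx_\mu$ in a unitary frame, the tension of the metric is a constant multiple of
$$\sum_\mu\partial_\mu(\Omega_\mu+\Omega_\mu^\dagger)+[\Omega_\mu,\Omega_\mu^\dagger].$$
The diagonal form $\Lambda$ has harmonic entries, so its own contribution vanishes. The commutators with $d\mathfrak A$ involve only entries between different blocks. Hence, for $k$ large, the tension of $h_n^\circ$ with respect to a smooth metric on $C$ is at most $A|z|^{1/r-2}$ near the punctures. It is bounded elsewhere.

\smallskip\noindent\emph{Step 3: bounded oscillation.} For $1\le p\le r$ put
$$u_p=\log\tr\Lambda^p\big((h_n^\circ)^{-1}h_n\big).$$
As a function of a pair of points of $GL_r(\CC)/U(r)$, this expression is Lipschitz. It is also convex, since along a geodesic the trace is a positive combination of exponentials. As $h_n$ is harmonic, the chain rule bounds $\Delta u_p$ below by $-A$ times the norm of the tension of $h_n^\circ$.

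The $v_j$ are sections of $\cP_0$, so $|v_j|_{h_n}=O(|z|^{-1})$. Thus $u_p+2r\log|z|$ is bounded above near each puncture, with a bound that may depend on $n$. Let $\beta$ be a fixed function, smooth away from the punctures and equal to $2r\log|z|+A|z|^{1/r}$ near them. For $A$ large, $u_p+\beta$ has Laplacian bounded below independently of $n$. Being bounded above, it extends across the punctures as a quasi-subharmonic function. By compactness of such functions, $u_p$ is bounded in $L^1(C)$ modulo constants.

\smallskip\noindent\emph{Step 4: the Higgs field.} Let $U$ be a small disc away from the punctures, and choose a convergent sequence of flat frames on it. Let $G$ be the matrix of $h_n$ in this frame, and put $l_p=\log\tr\Lambda^pG$. Then $l_p-u_p$ is bounded, so $l_p$ is bounded in $L^1(U)$ modulo constants.

A constant unitary matrix $g$ has columns $g_1,\dots,g_r$ which are flat sections. Put
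$$b_p=\log|g_1\wedge\dots\wedge g_p|^2_{h_n}\le l_p .$$
At each point, the mean of $l_p-b_p$ over $g\in U(r)$ is bounded in terms of $r$. To see this, diagonalize $G$ with decreasing eigenvalues. Then $l_p-b_p\le A-\log|m_p(g)|^2$, where $m_p$ is the leading $p\times p$ minor, and $\log|m_p|$ is integrable on $U(r)$. So for each $n$ we can choose $g$ with $\sum_p\int_U(l_p-b_p)\le A$. The $b_p$ are then bounded in $L^1(U)$ modulo constants.

Let $\Psi=\theta+\theta^\dagger$ be the self-adjoint part of $\nabla_n$. Let $\Pi_p$ be the orthogonal projection on the span of $g_1,\dots,g_p$. Since the $g_j$ are flat and $h_n$ is harmonic, we have, for the Euclidean Laplacian,
$$db_p=-2\tr(\Pi_p\Psi),\qquad \Delta b_p=4\,|(1-\Pi_p)\Psi\Pi_p|^2 .$$
In the Gram--Schmidt frame, the first formula controls the diagonal entries of $\Psi$ and the second controls the others. Thus
$$|\theta|\le A\sum_p\big(|db_p|+(\Delta b_p)^{1/2}\big).$$
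The $b_p$ are subharmonic and bounded in $L^1(U)$ modulo constants. So $\Delta b_p$ and $db_p$ are bounded in $L^1$ on a smaller disc, and the same is true of $\theta$.

Let $c_j$ be the coefficient of degree $j$ in $\theta$ of the characteristic polynomial. The function $|c_j|^{1/j}\le A|\theta|$ is subharmonic, and hence bounded on a still smaller disc. As $c_j$ lies in a fixed finite dimensional space of meromorphic differentials, it is bounded in that space. \qed

\section{The homeomorphism theorem}\label{s-main}

We can now assemble the proofs of the results stated in the introduction. Let $\lambda\in\{0,1\}$, and let $Z_\lambda\subset M^C_\lambda$ be the image of $\res_\lambda$. Let $R^{ss}_\lambda\subset R_\lambda$ be the open subset where the restriction to $C$ is semistable of degree $0$, and let $\pi:R_\lambda^{ss}\to M^C_\lambda$ be the induced morphism. Let $R^h_\lambda\subset R^{ss}_\lambda$ be the set of points whose fiber is some $V^\lambda(H)$ with $H\in\cH(\tau)$.

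\begin{prop}\label{p-lift}
If $\res_\lambda(H_n)$ converges in $M^C_\lambda$, then $\chi(H_n)$ is bounded. Consequently $Z_\lambda$ is closed, and $\res_1\circ\res_0^{-1}:Z_0\to Z_1$ is a homeomorphism.
\end{prop}

\pf We may pass to a subsequence as in \eqref{e-KN}. The characteristic polynomials of the $H_n|_C$ are then bounded. This is clear for $\lambda=0$, and it is Proposition~\ref{p-energy} for $\lambda=1$. By Proposition~\ref{p-curve}(2), the $\chi(H_n)$ are bounded.

By Theorem~\ref{t-compact}, every subsequence has a further subsequence with a limit $H_\infty\in\cH(\tau)$, along which $\res_\mu(H_n)\to\res_\mu(H_\infty)$ for both $\mu=0$ and $\mu=1$. Taking $\mu=\lambda$ shows that the limit of $\res_\lambda(H_n)$ is $\res_\lambda(H_\infty)$. So $Z_\lambda$ is closed. Since $\res_\lambda$ is injective, $H_\infty$ does not depend on the subsequence. Taking $\mu=1-\lambda$ then gives continuity of the bijection $Z_\lambda\to Z_{1-\lambda}$. \qed

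\begin{prop}\label{p-alg}
The subset $Z_\lambda$ is Zariski closed in $M^C_\lambda$, and $R^h_\lambda$ is constructible.
\end{prop}

\pf By Lemma~\ref{l-Rh}, $R^h_\lambda$ is a countable intersection of constructible sets. By Lemma~\ref{l-count}, so is its image $Z_\lambda$. As $Z_\lambda$ is closed, the same lemma shows that it is Zariski closed. By Proposition~\ref{p-curve}(1), $R^h_\lambda$ consists of the points of $\pi^{-1}(Z_\lambda)$ whose restriction to $C$ is polystable. It is therefore constructible. \qed

\noindent\textit{Proof of Theorem~\ref{ti1}:} Let $M$ be the seminormalization of the reduced variety $Z_\lambda$, with $\lambda=0$ in the Dolbeault case and $\lambda=1$ in the de Rham case. It is quasi-projective, and $M\to Z_\lambda$ is a homeomorphism.

A family as in (a) restricts to a family of semistable objects on $C$. This gives a morphism $S\to M^C_\lambda$ with image in $Z_\lambda$. It lifts to $M$ because $S$ is seminormal, which proves (a).

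For (b), let $\phi:M\to Y$ be a map whose composites with all classifying maps are morphisms. Choose a compactification $\overline Y$ of $Y$. Cutting $R^h_\lambda$ into finitely many smooth locally closed subvarieties shows that the graph $\Gamma'\subset R_\lambda\times\overline Y$ of $\phi\circ\pi|_{R^h_\lambda}$ is constructible. Hence the graph $\Gamma\subset M\times\overline Y$ of $\phi$ is constructible.

We claim that $\Gamma$ is closed. Suppose that $(z_n,\phi(z_n))\to(z,w)$. By Proposition~\ref{p-lift} and Theorem~\ref{t-compact}, a subsequence of $(z_n)$ lifts to points $y_n\in R^h_\lambda$ which converge to a point $y\in R^h_\lambda$ over $z$. So $(y,w)$ lies in the closure of $\Gamma'$. There is thus a smooth pointed curve $(T,0)$ and a morphism $T\to R_\lambda\times\overline Y$ which sends $0$ to $(y,w)$ and $T-\{0\}$ into $\Gamma'$. All fibers of the induced family over $T$ are of harmonic type and of type $\tau^\lambda$. The hypothesis on $\phi$ gives $w=\phi(z)$, and the claim follows.

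So $\Gamma$ is a closed subvariety, and $\Gamma\to M$ is proper and bijective. It is an isomorphism, because $M$ is seminormal and the characteristic is zero. Hence $\phi$ is a morphism. Finally, (a) and (b) show that the identity map between any two such structures is a morphism, which gives uniqueness. \qed

\noindent\textit{Proof of Theorem~\ref{ti2}:} The first assertion is now Proposition~\ref{p-lift}. The characteristic polynomial varies algebraically in families and is the same for $V$ and $\gr V$. So $\chi:M_{Dol}(\tau)\to B$ is a morphism by Theorem~\ref{ti1}(b). It is proper by Theorem~\ref{t-compact}. \qed

\noindent\textit{Proof of Corollary~\ref{ci3}:} The Deligne--Malgrange filtration identifies flat bundles with good formal structure on $\X$ with those good filtered flat bundles whose KMS spectra consist of pairs $(-\re\beta,\beta)$. The numbers $\exp(-2\pi i\beta)$ are the eigenvalues of formal monodromy. Such a filtered bundle is of harmonic type exactly when the flat bundle is semisimple \cite[Section~2.7 and Chapter~16]{M2}. The transformation in Theorem~\ref{t-moch}(3) is invertible, so the type of $V$ is $\tau^1$ for a unique $\tau$. The set in the statement is then $M_{DR}(\tau)$, and Theorems~\ref{ti1} and~\ref{ti2} apply. \qed

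When $\Theta=0$ the Betti space can be added to the picture. Prescribe the characteristic polynomial of the local monodromy around each $D_i$. Let $M_B$ be the corresponding closed subvariety of the $GL_r$-character variety of $X$, and let $\tau$ be the type obtained from these eigenvalues as in the previous proof.

\begin{cor}\label{c-betti}
The spaces $M_B$, $M_{DR}(\tau)$ and $M_{Dol}(\tau)$ are homeomorphic.
\end{cor}

\pf The monodromy map $M_{DR}(\tau)\to M_B$ is bijective by \cite{De}. It is continuous by Proposition~\ref{p-lift} and Theorem~\ref{t-compact}(1). We show that it is proper.

A convergent sequence in $M_B$ has a subsequence which lifts to a convergent sequence of semisimple representations \cite{Ne}. The eigenvalues of the local monodromies are fixed, so their logarithms are given by fixed polynomials. Hence the Deligne extensions on $C$ form an analytic family. Propositions~\ref{p-energy} and~\ref{p-curve}(2) bound the $\chi(H_n)$, and Theorem~\ref{t-compact} gives a convergent subsequence in $M_{DR}(\tau)$. \qed

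\noindent
Our method sees only the underlying seminormal varieties. It does not produce the derived symplectic leaves proposed in \cite{PT}. We have also kept the type fixed, and we have not treated the moduli of Stokes data.

\appendix
\section{Countably constructible subsets}

This appendix shows that $R^h_\lambda$ is defined by countably many algebraic conditions, and explains why that is enough. We call a subset of a complex variety \emph{countably constructible} if it is a countable intersection of constructible subsets.

\begin{lem}\label{l-count}
\begin{enumerate}
\item[(1)] Countably constructible subsets are stable under finite unions, countable intersections, images and inverse images. If $Y\subset S\times T$ is countably constructible, so is the set of $s$ with $\{s\}\times T\subset Y$.
\item[(2)] Consider countably many polynomial equations in countably many unknowns, whose coefficients are regular functions on $S$. The set of points of $S$ at which they have a solution is countably constructible.
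\item[(3)] A closed countably constructible subset is Zariski closed.
\end{enumerate}
\end{lem}

\pf A decreasing sequence of non-empty constructible sets has non-empty intersection. Indeed, their Zariski closures stabilize, so each set eventually contains a dense Zariski open subset of one irreducible variety, and Baire's theorem applies. Applying this to the fibers of a morphism shows that the image of a decreasing intersection is the intersection of the images. The rest of (1) follows from Chevalley's theorem.

For (2), it suffices to show that a countable system over $\CC$ has a solution if all its finite subsystems do. The equations generate a proper ideal in a polynomial ring over a countable subfield $k_0\subset\CC$. The residue field of a maximal ideal containing it is countable, so it embeds in $\CC$ over $k_0$. This gives a solution.

For (3), let $W$ be an irreducible component of the Zariski closure of $Y=\bigcap Y_j$. Each $Y_j$ contains a dense Zariski open subset of $W$. By Baire's theorem $Y\cap W$ is dense in $W$. If $Y$ is closed, it therefore contains $W$. \qed

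\begin{lem}\label{l-Rh}
The subset $R^h_\lambda\subset R_\lambda$ is countably constructible.
\end{lem}

\pf The Chern numbers are locally constant on $R_\lambda$. A fiber $V$ is polystable of degree $0$ if and only if its identity is a sum of $r$ orthogonal idempotent endomorphisms, whose images are zero or stable of degree $0$. Such systems of idempotents are parametrized by a variety over $R_\lambda$. The absence of a destabilizing subsheaf with a given Hilbert polynomial is a constructible condition on that variety, by the existence of Quot schemes. So polystability is countably constructible, by Lemma~\ref{l-count}(1).

Fix $V^\circ=V^\lambda(H^\circ)$ with $H^\circ\in\cH(\tau)$. The irregular values in \eqref{e-good} are unique. Hence $V$ is good of type $\tau^\lambda$ if and only if the following holds at every $x\in D$: the bundles $V$ and $V^\circ$ have decompositions \eqref{e-good} with the same formal series $\fa$ and the same ranks, and with the same KMS spectrum if $x$ is a smooth point of $D$.

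Cut $R_\lambda\times D$ into finitely many locally closed pieces, over which \'etale coordinates at $x$ and frames as in \eqref{e-split} can be chosen algebraically. There are finitely many ways to distribute the ranks and weights among the summands. For each of them, our condition is the solvability of a countable system of polynomial equations. The unknowns are the Taylor coefficients of the $\fa$, and of the formal changes of frame and their inverses. By Lemma~\ref{l-count}(2) the condition defines a countably constructible subset of $R_\lambda\times D$. By Lemma~\ref{l-count}(1), requiring it for all $x\in D$ defines a countably constructible subset of $R_\lambda$. \qed

\end{document}
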